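# Interlacing in a random environment and the exponent 2/3 at the turning points of lozenge tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Where the liquid region of a tiling of size $N$ touches the boundary, the tiles of one type interlace. For uniform weights they lie at distances of order $\sqrt N$, the scale of the GUE-minor and discrete tacnode processes. We give the lozenges independent random log-weights with an arbitrary bounded, nondegenerate law. We show that the $k$ interlacing tiles on the $k$th line then spread over a distance $N^{2/3+o(1)}k^{1/3}$. The upper bound holds for all boundary data, and the lower bound for domains of a fixed, sufficiently elongated shape. The proof combines an exact conservation law for Gelfand–Tsetlin patterns in a Brownian environment with an induction over scales.

**Contents.** 1. Introduction. 2. Tilings with random weights: geometry and main results. 3. A conservation law for Brownian patterns. 4. The response to a drift. 5. Rows of nearly maximal energy. 6. From tilings to Brownian patterns. 7. The outermost paths. 8. The induction over scales. 9. The first two rows.

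## 1. Introduction

The boundary between the frozen and liquid parts of a large random tiling carries a short list of limit processes, conjectured in [ADPZ] to be complete for a large class of periodic models. Some of these are *discrete-continuous*: one lattice direction survives in the limit, and the tiles of one type, the *dots*, interlace on consecutive lines. The basic example is the GUE-minor process at a turning point [JN, OR, GP]. It appears in general domains [AG] and, with marks, for periodic weights [BB]. Its two-sided version is the discrete tacnode process, which Adler, Johansson and van Moerbeke found for both lozenges and dominos; see [AJvM]. Both processes live on the scale $\sqrt N$.

The authors of [AJvM] ask whether such a limit is universal, that is, whether the interlacing alone produces it. A severe test is to make the weights random. Moving a dot by $t$ steps changes $t$ tiles, and hence the log-weight by about $\sqrt t$, so even weak disorder should matter.

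Duits and Van Peski [DVP] found an exactly solvable example, the Aztec diamond with Gamma weights, in which three of the four turning points fluctuate on the scale $N^{2/3}$. They suggest that this exponent is the generic one. Their proof uses a property of domino shuffling which, as they show, characterizes the Gamma laws. Weights that are constant along rows [BPZ, MT] behave differently. This leaves two questions:

*(i) Which scale replaces $\sqrt N$ when the law of the weights is arbitrary?*

*(ii) Which curve replaces the parabola along which the liquid region touches the boundary?*

We prove that the scale is $N^{2/3}$ and that the contact is cubic, both at the level of exponents. The upper bounds hold for all boundary data. The lower bounds require the domain to be elongated by a large constant factor, independent of $N$.

A tiling with random weights is a system of about $N$ non-intersecting directed polymers. For a single path in a thin rectangle, universality follows from a Brownian approximation [BS, BM], and a general result for last passage percolation has been announced in [BYZ]. Exponents for several paths in solvable last passage models were found in [BGHH]. We use none of these results.

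Our starting point is that the dots become sparse near the turning point, so that the Brownian approximation improves from one scale to the next. To exploit this we need sharp estimates for the Brownian model with *arbitrary* boundary data, for which no formula for the law is available. They come from the identity of Proposition 3.1, which appears to be new. The exchange of Brownian lines that accompanies it is due to O'Connell and Yor [OY1]; see also [BBO]. Locating paths through their response to a drift is an idea from [BCS] and from the tangent method [CS].

## 2. Tilings with random weights: geometry and main results

A *row* of length $k$ is a sequence $x=(x_1\ge\dots\ge x_k)$. Its sum is $|x|$ and its mean is $\bar x$. We put
$$D_m(x)=x_m-x_{k+1-m},\qquad D(x)=D_1(x).$$
A *pattern* is a sequence of rows $Y^1,\dots,Y^K$ of lengths $1,\dots,K$ with $Y^{k+1}_a\ge Y^k_a\ge Y^{k+1}_{a+1}$. The diameter $D(Y^k)$ is nondecreasing in $k$.

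Lozenge tilings of a trapezoid of height $N$, with $N$ dents on its long side, correspond to integer patterns $\lambda$ with a prescribed top row $\lambda^N\ge0$. Such a pattern is also a system of vertex-disjoint up-right paths in $\mathbb Z^2$. Path $a$ starts at $(-a,a)$ and leaves the line $k\ge a$ at abscissa $\lambda^k_a-a$. The three types of lozenges are the vertical edges of the paths (the dots), their horizontal edges, and the unvisited vertices. The *turning point* is $X=\lambda^1_1$.

Give every edge and vertex a weight $e^{\omega}$. Assume that the $\omega$ are independent and bounded, with laws depending only on the type, and that
$$\sigma^2:=\operatorname{Var}\omega_{\rm horizontal}+\operatorname{Var}\omega_{\rm vertex}>0 .$$
Given the weights, a tiling is chosen with probability proportional to the product of the weights of its lozenges. This is the *quenched* law, and $\mathbb P$ is its average over the weights.

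A statement holds *with overwhelming probability* (w.o.p.) if, for every $p$, outside a set of weights of probability $O(N^{-p})$, its quenched probability is $1-O(N^{-p})$ simultaneously for all admissible top rows.

**Theorem 2.1.** *Fix $L\ge1$ and $0<\varepsilon<1/10$, and let $\lambda^N$ have entries in $[0,LN]$. There is a constant $C$ such that the following hold w.o.p.*

*(a) For all $1\le k\le N$,*
$$D(\lambda^k)\le CN(k/N)^{1/3-\varepsilon}.$$

*(b) For $0<\kappa<1/2$ there is $L_0$, depending only on $\kappa$ and the laws of the weights, such that if*
$$L\ge L_0,\qquad D_{\lceil\kappa N\rceil}(\lambda^N)\ge\kappa LN,\tag{2.1}$$
*then for all $N^\varepsilon\le k\le N$,*
$$D(\lambda^k)\ge C^{-1}N(k/N)^{1/3+\varepsilon}.$$

**Theorem 2.2.** *For deterministic top rows in $[0,LN]$ satisfying (2.1), and every $\varepsilon>0$,*
$$\mathbb P\big(D(\lambda^2)\le N^{2/3-\varepsilon}\big)\to0,\qquad \sup_y\mathbb P\big(|X-y|\le N^{2/3-\varepsilon}\big)\to0 .$$
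*Consequently $D(\lambda^k)=N^{2/3+o(1)}k^{1/3}$ in probability, uniformly in $2\le k\le N$.*

The hexagon with sides $\alpha N,(1-\alpha)N,LN$ has a top row taking the two values $0$ and $LN$. It satisfies (2.1) once the constant $L$ is large. For this hexagon the GUE-minor limit therefore fails, whatever the centering. Taking $k=tN$ shows that the liquid region has width $t^{1/3+o(1)}N$ as $t\to0$, against $t^{1/2}N$ for uniform weights.

*Remark 1.* Theorem 2.1 is uniform in the top row, which may thus be random and depend on the weights. By conditioning on the $N$th row, part (a) applies to every domain in which the dots on $N$ consecutive lines along a side of length $O(N)$ form a pattern, as in [AG].

*Remark 2.* We expect that $L\ge L_0$ can be dropped, but do not prove it. We also do not identify a limit process, bound from above the fluctuations of $X$ about a deterministic point, or treat the two-sided patterns with filaments of [AJvM].

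*Outline of the paper.* Sections 3 and 4 compute, up to controlled factors, how a Brownian pattern responds to a drift on some of its lines. Section 5 turns this into bounds on every row of nearly maximal energy, and Section 6 shows that the rows of a tiling are such rows. This controls all but a small fraction of the paths, and the rest are handled in Section 7. Sections 8 and 9 prove the two theorems. Constants $c,C>0$ are absolute in Sections 3–5, and later may depend on the laws of the weights.

## 3. A conservation law for Brownian patterns

Let $B_1,B_2,\dots$ be independent two-sided standard Brownian motions. Let $x$ be a row of length $K$ in $[0,W]$, and let $\mathcal G(x)$ be the set of real patterns with top row $x$.

In $Y\in\mathcal G(x)$, path $a$ occupies line $k$ from $Y^{k-1}_a$ to $Y^k_a$, where $Y_k^{k-1}=0$. The occupation of line $k$ is $\eta_k=n_k-n_{k-1}\in\{0,1\}$, with $n_k(s)=\#\{a:Y^k_a>s\}$. The vacant parts of the lines form down-right paths, which we call *holes*. For drifts $h\in\mathbb R^K$ set
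$$T_k=\int_0^W\eta_k\,ds=|Y^k|-|Y^{k-1}|,\qquad H=\sum_k\int_0^W\eta_k\,dB_k,\qquad H_h=H+\sum_kh_kT_k,$$
$$\Psi(x;h)=\mathbb E\max_{\mathcal G(x)}H_h,\qquad\Psi(x)=\Psi(x;0).$$
The energy is a sum of functions of single entries. Hence
$$H_h(Y\vee Y')+H_h(Y\wedge Y')=H_h(Y)+H_h(Y').\tag{3.1}$$
The reflection $s\mapsto W-s$ exchanges paths with holes and $h$ with $-h$.

Besides Gaussian concentration, we use two standard facts.

First, let $f$ range over the $\{0,\pm1\}$-valued functions on an interval of length $S$ with at most $n$ jumps and $\|f\|_1\le V$. Their covering number at $L^2$-radius $r\le\sqrt S$ is at most $(CS/r^2)^n$, so Dudley's bound gives
$$\mathbb E\sup_f\Big|\int f\,dB\Big|\le C\sqrt{nV\log(2+S/V)}.\tag{3.2}$$
We apply this to several lines by concatenating them. In particular $\Psi(x)\le CK^{3/2}W^{1/2}$.

Second, for the top row with $i$ entries $t$ and $K-i$ entries $0$, $\max H$ has the law, as a process in $t$, of the sum of the $i$ largest eigenvalues of a $K\times K$ Hermitian Brownian motion [OY2, Do]. Taking $i=1$, the largest absolute energy $\Pi$ of one up-right or down-right path in $[0,W]\times\{1,\dots,K\}$ satisfies
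$$\mathbb E\,\Pi\le C\sqrt{KW}.\tag{3.3}$$

Since $\Psi$ is continuous in $x$, we may assume in this section and the next that the $x_a$ are distinct and lie in $(0,W)$. Put
$$Z=\int_{\mathcal G(x)}e^{\beta H_h}dY,\qquad \Psi_\beta=\beta^{-1}\mathbb E\log Z .$$
As $\beta\to\infty$, $\beta^{-1}\log Z\to\max H_h$ in $L^1$.

Let the matrix units $E_{ij}$ act as derivations on the exterior algebra of $\mathbb R^K$, whose basis vectors are the sets of occupied lines. Then $E_{ij}$ moves a path from line $j$ to line $i$, with a sign that is $+$ if $|i-j|\le1$. Put $b_k(s)=\beta(B_k(s)+h_ks)$. Start at $s=0$ with all lines occupied, evolve with the generator
$$\mathcal A(s)=\sum_kb_k'(s)E_{kk}+\sum_kE_{k+1,k},$$
and at each $x_a$ delete the path on line $K$, getting zero if there is none.

The coefficient of the empty state at $s=W$ is $Z$, as one sees from the finite expansion in the jumps. This expansion also makes sense for continuous $b_k$. Deletion commutes with $E_{ij}$ for $i<j$. Write $\langle O(s)\rangle$ for the same coefficient with an operator $O$ inserted at $s$, divided by $Z$. For diagonal $O$ this is the Gibbs average.

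The quantity
$$e_k(s)=\langle E_{k,k+1}(s)\rangle\ge0$$
is the relative weight of configurations with one *downward* jump at $s$.

**Proposition 3.1.** *Let $F(a)=\int_0^\infty e^{-t}\log(1+at)\,dt$. For $1\le k<K$,*
$$\mathbb E\langle T_k-T_{k+1}\rangle=(h_k-h_{k+1})\ \mathbb E\int_0^W\beta^{-1}F\big(\beta^2e_k(s)\big)\,ds.\tag{3.4}$$

By Lemma 3.2 below, the left side does not change when the two lines are moved, with their drifts, to another height. The integral on the right is therefore conserved from level to level.

*Proof.* Replace the $B_j$ by their linear interpolations on a fine grid. Put $e=e_k$, $d=b_k-b_{k+1}$ and $\zeta=E_{kk}-E_{k+1,k+1}$. Since $[E_{k,k+1},\mathcal A]=\zeta-d'E_{k,k+1}$,
$$e'=\langle\zeta\rangle-d'e,\qquad e(0)=e(W)=0.\tag{3.5}$$
Let $\varphi(e)=\beta^{-2}F(\beta^2e)$. From
$$\frac{F(a)}a=\int_0^\infty\frac{e^{-t}\,dt}{1+at},\qquad aF'(a)=\int_0^\infty\frac{at\,e^{-t}\,dt}{1+at}$$
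we get
$$\varphi(e)/e+\beta^2e\varphi'(e)=1,\tag{3.6}$$
with both terms nonnegative. Multiplying (3.5) by $\varphi(e)/e$ and integrating gives
$$\int_0^W\langle\zeta\rangle\frac{\varphi(e)}e\,ds=\int_0^W\varphi(e)\,d'\,ds .$$
For $s$ in a cell $J$ of the grid, Gaussian integration by parts gives
$$\mathbb E[\varphi(e)d']=\beta(h_k-h_{k+1})\mathbb E\varphi(e)+\frac{\beta^2}{|J|}\,\mathbb E\Big[\varphi'(e)\int_J\big(\langle\zeta(y)E_{k,k+1}(s)\rangle-\langle\zeta(y)\rangle e(s)\big)dy\Big].$$
Both correlations are at most $e(s)$ in absolute value. By (3.6), dominated convergence therefore applies as the mesh tends to zero.

Just before a downward jump $\zeta=-1$, and just after it $\zeta=1$. The first correlation is thus asymptotic to $\operatorname{sign}(y-s)e(s)$, and it disappears on integrating over $s,y\in J$. In the limit,
$$\mathbb E\int_0^W\langle\zeta\rangle\big(\varphi(e)/e+\beta^2e\varphi'(e)\big)ds=\beta(h_k-h_{k+1})\,\mathbb E\int_0^W\varphi(e)\,ds .$$
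By (3.6) this is (3.4). ∎

**Lemma 3.2.** *Let $h_k>h_{k+1}$, $d=b_k-b_{k+1}$, and*
$$R(s)=\int_{-\infty}^se^{d(y)-d(s)}dy .$$
*Subtract $\int_0^s1/R$ from $b_k$ and add it to $b_{k+1}$. The new environment has the law of the old one with $h_k,h_{k+1}$ exchanged, and $Z$ is unchanged. For $j>k+1$, the correlation $\langle E_{k+1,j}\rangle$ becomes $\langle E_{k+1,j}\rangle+\langle E_{kj}\rangle/R$, and those $\langle E_{ij}\rangle$ with $i>k+1$ are unchanged. Moreover $e_k\le R$ and $\mathbb E(1/R)=\beta(h_k-h_{k+1})$.*

*Proof.* The statement about the law is the Burke theorem of [OY1]. It also gives the mean of the stationary process $1/R$.

The function $q=-1/R$ solves $q'=qd'+q^2$. Hence the gauge transformation $g=\exp(qE_{k,k+1})$ changes $\mathcal A$ into $\mathcal A+q\zeta$, which is the new generator. It fixes the full and empty states and commutes with deletion. So $Z$ is unchanged, and $\langle O\rangle$ becomes $\langle g^{-1}Og\rangle$. These identities pass from smooth to continuous $b$ by approximation. Finally $e_k\le R$ follows from (3.5) and $|\langle\zeta\rangle|\le1$. ∎

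Thus $\Psi_\beta$ is symmetric in $h$, as well as convex. It is also submodular:
$$\partial_i\partial_j\Psi_\beta\le0\qquad(i\ne j).\tag{3.7}$$
By symmetry it suffices to check this for $i=1$, $j=K$. Then $T_1$ increases and $T_K$ decreases with $Y$, and the FKG inequality applies by (3.1). All three properties pass to $\Psi$.

## 4. The response to a drift

Let $\mathbf 1_m$ be the indicator of the first $m$ lines, and put
$$G_m(x;\delta)=\Psi(x;\delta\mathbf 1_m)-\Psi(x)-m\delta\bar x,\qquad \chi=W^{3/2}K^{-1/2}.$$
Convexity, symmetry and $\sum_kT_k=|x|$ imply $G_m\ge0$. The purpose of this section is to show that $G_m$ is of order $m\chi\delta^2$. The exponent $1/3$ comes from here: if $\chi$ is the same at all levels, the width must grow like the cube root of the level.

**Proposition 4.1.** *Let $m\le K/2$.*

*(a) If $|\delta|\le\sqrt{K/W}$, then $G_m(x;\delta)\le Cm\chi\delta^2$.*

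*(b) Let $A\ge2$, $K\ge A^C$ and $\Psi(x)\ge K^{3/2}W^{1/2}/A$. If $0\le\delta\le\sqrt{K/W}/(2A)$, then $G_m(x;\delta)\ge A^{-C}m\chi\delta^2$.*

For (a) we need a bound on all downward jumps at once.

**Lemma 4.2.** *Let all $|h_k|\le\delta$, and fix $s\in(0,W)$. There are random numbers $u_1\le\dots\le u_K$, not depending on $\beta$, such that $u_K-u_1\le2\Pi+2\delta W$ and*
$$|\langle E_{ij}(s)\rangle|\le e^{\beta(u_j-u_i+o(1))}\qquad(i<j).$$
*Here $o(1)\to0$ in $L^1$ as $\beta\to\infty$, uniformly in $s$.*

*Proof.* Take a finite grid containing $0,s,W$ and the $x_a$. Patterns on this grid are the integer flows from unit sources at the points $(0,k)$ to unit sinks at the points $(x_a,K)$. Horizontal edges have capacity one and carry the energy. Vertical edges point upwards and have infinite capacity and no energy.

For $i\le j$, let $v(i,j)$ be the increase in the maximal energy when a source at $(s,i)$ and a sink at $(s,j)$ are added. It equals the largest energy of a path from $(s,i)$ to $(s,j)$ in the residual network of an optimal flow, and this network has no cycle of positive energy [AMO, Ch. 9]. Hence $v(i,j)\ge0$ and $v(1,i)+v(i,j)\le v(1,j)$. So $u_j=v(1,j)$ is nondecreasing, and $v(i,j)\le u_j-u_i$.

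To bound $v(1,K)$, take an optimal flow with the extra source and sink. From $(s,1)$ follow used edges up and right until line $K$ is reached. From $(s,K)$ follow a hole, moving right along unused edges and down along used ones. By conservation of flow, the hole continues until it reaches abscissa $W$ or the point $(s,1)$. The two curves therefore meet.

Up to their first meeting point, erase the first curve and fill the second, removing one unit of flow from the vertical edges of each. This gives an ordinary pattern and changes the energy by at most $2\Pi+2\delta W$.

Now refine the grid. All these optimal values converge. Since $Z\langle E_{ij}(s)\rangle$ is a signed integral over configurations with the extra source and sink, of volume at most $C(K,W)$, the lemma follows. ∎

*Proof of Proposition 4.1.* By reflection assume $\delta>0$. Let $m$ lines have drift $\delta$ and $n=K-m$ lines drift $0$. Let $\Delta$ be the difference between the values of $\mathbb E\langle T\rangle$ on the two kinds of lines. It does not depend on the order of the lines, and
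$$\frac d{d\delta}\Psi_\beta(x;\delta\mathbf 1_m)=m\bar x+\frac{mn}K\Delta.\tag{4.1}$$

**Part (a).** Put a line of drift $\delta$ in position 1 and the lines of drift 0 in positions $2,\dots,n+1$. Move the first line upwards through the others by Lemma 3.2. Let $R_k=e^{\beta Q_k}$ be the function used in the $k$th exchange, and let $\tilde e_k$ be the value of $e_k$ just before it. In terms of the initial correlations,
$$\tilde e_k=\sum_{i\le k}\frac{\langle E_{i,k+1}\rangle}{R_i\cdots R_{k-1}},\qquad \tilde e_k\le R_k .$$
By Lemma 4.2, $\beta^{-1}\log\tilde e_k\le\min(t_k,Q_k)+o(1)$, where
$$t_k=\max_{i\le k}\,(u_{k+1}-u_i-Q_i-\dots-Q_{k-1})\ge0 .$$
These numbers satisfy $t_{k+1}=u_{k+2}-u_{k+1}+(t_k-Q_k)_+$. Since $\min(t,Q)=t-(t-Q)_+$, the sum telescopes:
$$\sum_{k\le n}\min(t_k,Q_k)\le u_{n+1}-u_1.$$
Also $\mathbb E(Q_k)_-\le\beta^{-1}\log(1+\beta\delta)\to0$, and $F(a)\le\log(1+a)$. Apply (3.4) before each exchange, and add the results. By (3.3),
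$$\limsup_{\beta\to\infty}n\Delta\le\delta W(2\mathbb E\Pi+2\delta W)\le C\delta W\sqrt{KW}.$$
Integrating (4.1) proves (a).

**Part (b).** By (3.7), removing the drift from some lines can only increase $\mathbb E\langle T\rangle$ on the others. In view of (4.1), it is thus enough to show that $\liminf_\beta\Delta\ge A^{-C}\chi\delta$ for the alternating drifts $h=(\delta,0,\delta,0,\dots)$.

Let $Y$ maximize $H_h$, and put $V_k=\|\eta_k-\eta_{k+1}\|_1$. We first show that
$$\sum_{k<K}\mathbb EV_k\ge A^{-C}KW.\tag{4.2}$$
We have $\mathbb EH(Y)\ge\Psi(x)-K\delta W\ge K^{3/2}W^{1/2}/(2A)$. Group the lines into blocks of $b$, and replace each $\eta_k$ by the occupation of the first line of its block. By (3.2), applied to the sum of the $B_k$ over each block, the resulting energy has mean at most $CK^{3/2}W^{1/2}b^{-1/2}$.

The replacement has $L^1$-size at most $b\sum V_k$. Suppose $b\sum\mathbb EV_k\le\theta^2KW$. Then this size exceeds $\theta KW$ with probability at most $\theta$. Using (3.2) outside that event and Cauchy–Schwarz on it,
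$$\mathbb EH(Y)\le CK^{3/2}W^{1/2}(b^{-1/2}+\theta^{1/3}).$$
For $b$ and $1/\theta$ large powers of $A$ this is a contradiction, which proves (4.2).

Fix $k$ with $\mathbb EV_k\ge A^{-C}W$. Given the rows $k\pm1$, the entry $Y^k_a$ is free to move in an interval $I_a$. The union of these intervals is exactly the set where $\eta_k\ne\eta_{k+1}$.

Cut $[0,W]$ into cells of length $3r$, where $r=A^{-C'}W/K$. Call a cell *deep* if the function $(b_k-b_{k+1})/\beta$, at both ends of the cell, exceeds its maximum over the middle third by $\sqrt r$. Since $\delta\sqrt r\le1$, the cells are deep independently, with probability at least $c$.

There are at most $\exp(CK\log A^{C'})$ unions $U$ of at most $K$ runs of cells. An exponential moment and a union bound give
$$\mathbb E\max_U\big(c\,\#\{\text{cells of }U\}-\#\{\text{deep cells of }U\}\big)\le CK\log A^{C'}.$$
The intervals $I_a$ contain at least $V_k/(3r)-2K$ cells. So for large $C'$ they contain on average at least $K$ deep cells.

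Let $s$ be in the middle third of a deep cell in $I_a$. Add to $Y$ a downward jump at $s$, and an upward jump at the end of the cell on the opposite side of $s$ from $Y^k_a$. This is an admissible configuration, with energy at least $\max H_h+\sqrt r$. Its neighbourhoods have positive volume, so $\liminf\beta^{-1}\log e_k(s)\ge\sqrt r$.

Since $F\ge0$ and $F(a)\ge\log a-1$, (3.4) and Fatou's lemma give $\liminf\Delta\ge\delta Kr^{3/2}\ge A^{-C}\chi\delta$. ∎

## 5. Rows of nearly maximal energy

Let $k<K$, and let $z$ be a possible $k$th row of a pattern in $\mathcal G(x)$. Let $\Psi(z,x)$ be the expected maximal energy of the lines $k+1,\dots,K$, with these two rows fixed. The *deficit* of $z$ is the deterministic number
$$\operatorname{def}(z,x)=\Psi(x)-\Psi(z)-\Psi(z,x)\ge0 .$$
This section shows that a row of small deficit is neither too wide nor too narrow.

**Lemma 5.1.** *The functions $\Psi(z)$ and $\Psi(z,x)$ are concave. Moreover $\Psi(z+z')^2\ge\Psi(z)^2+\Psi(z')^2$, and for $m\le k/2$,*
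$$\Psi(z)\ge c\,m\sqrt{kD_m(z)}.\tag{5.1}$$

*Proof.* Both functions are supermodular by (3.1), and invariant under a common translation of all their variables. After mollification, their Hessians have nonnegative off-diagonal entries and zero row sums. They are therefore negative semidefinite. (This argument is standard in discrete convex analysis [Mu].)

Brownian scaling gives $\Psi(tz)=\sqrt t\,\Psi(z)$. So $\Psi^2$ is nonnegative, quasi-concave and homogeneous of degree one, hence superadditive.

Up to a translation, $z=\sum_i(z_i-z_{i+1})\mathbf 1_i$. The number $\Psi(\mathbf 1_i)$ is the mean sum of the $i$ largest eigenvalues of a $k\times k$ GUE matrix, which is at least $c\min(i,k-i)\sqrt k$. Keeping the terms $m\le i\le k-m$ gives (5.1). ∎

**Proposition 5.2.** *For $m\le\min(k,K/2)$ and $0<\delta\le\sqrt{K/W}$,*
$$\max(z_m-\bar x,\ \bar x-z_{k+1-m})\le C\Big(\chi\delta+\frac k{\delta^2}+\frac{\operatorname{def}(z,x)}{m\delta}\Big).\tag{5.2}$$

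*Proof.* We have $\Psi(x;\pm\delta\mathbf 1_m)\ge\Psi(z;\pm\delta\mathbf 1_m)+\Psi(z,x)$. So Proposition 4.1(a) gives
$$G_m(z;\pm\delta)\pm m\delta(\bar z-\bar x)\le Cm\chi\delta^2+\operatorname{def}(z,x).$$
Since $G_m\ge0$, both $m\delta|\bar z-\bar x|$ and $G_m(z;\delta)$ are at most twice the right side. By reflection, it remains to prove
$$G_m(z;\delta)\ge\tfrac12m\delta(z_m-\bar z)-Cmk/\delta.\tag{5.3}$$

Let $Y$ and $Y_*$ maximize $H_{\delta\mathbf 1_m/2}$ for the top rows $z$ and $z_m\mathbf 1_m\le z$ respectively. By (3.1), $Y\vee Y_*$ is again a maximizer for $z$. Hence
$$\Psi(z;\delta\mathbf 1_m)\ge\Psi(z;\tfrac\delta2\mathbf 1_m)+\tfrac\delta2\mathbb E|Y_*^m|\ge\Psi(z)+\tfrac\delta2\big(m\bar z+\mathbb E|Y_*^m|\big).$$

Put $w_a=z_m-(Y_*)^m_a$. Compare $Y_*$ with the pattern in which the $m$ paths stay on the first $m$ lines until $z_m$. The two differ by $m$ paths above line $m$ and $m$ holes on the first $m$ lines, the $a$th of each lying over $[z_m-w_a,z_m]$.

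Let $\Pi(w)$ be the quantity in (3.3) for $[z_m-w,z_m]$ and $k$ lines. Optimality of $Y_*$ gives $\frac\delta2\sum w_a\le2\sum\Pi(w_a)$, and so
$$\tfrac\delta4\sum_aw_a\le m\sup_{w\ge0}\big(2\Pi(w)-\tfrac\delta4w\big).$$
By (3.3) and concentration on dyadic ranges of $w$, the supremum has mean at most $Ck/\delta$. This proves (5.3). ∎

Define
$$W_k=W(k/K)^{1/3},\qquad\delta_k=\sqrt{k/W_k},\qquad S_k=k^{3/2}W_k^{1/2}.$$
Then $\delta_k\le\sqrt{K/W}$, $\ \chi\delta_k=k/\delta_k^2=W_k$, and $S_k=k\chi\delta_k^2$.

**Proposition 5.3.** *There is $C_1$ with the following property. Suppose $A\ge2+\log(K/k)$, $\ \Psi(x)\ge K^{3/2}W^{1/2}/A$, and*
$$\operatorname{def}(z,x)+K\sqrt{W\log K}\le A^{-C_1}S_k .$$
*Then $\Psi(z)\ge A^{-C_1}S_k$.*

*Proof.* The last hypothesis implies $k\ge A^{C_1}$. We first construct one wide row $z'$ of small deficit, and then use concavity.

Let $m=\lfloor k/2\rfloor$. Let $\gamma(\cdot\,;\delta)$ be the increase of $\Psi$ when the first $m$ lines get drift $\delta$ and the next $m$ get drift $-\delta$. Take $\delta=\delta_k/b$, where $b$ is a large power of $A$. Submodularity gives $\gamma(x;\delta)\ge G_m(x;\delta)$. Convexity gives $2\gamma(x;2\delta)\le G_m(x;4\delta)+G_m(x;-4\delta)$. By Proposition 4.1,
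$$\gamma(x;\delta)\ge\frac{S_k}{ab^2},\qquad\gamma(x;2\delta)\le\frac{CS_k}{b^2},$$
where $a=A^C$ does not depend on $b$.

Round all patterns down to the grid $(W/K^2)\mathbb Z\cup\{x_1,\dots,x_K\}$. By (3.2) this costs at most $CK\sqrt{W\log K}$ in expected energy. There are then $e^{O(K\log K)}$ possible $k$th rows. By Gaussian concentration, exchanging the expectation with the maximum over these rows costs no more than that. So there is a row $z'$ with
$$\gamma(z';\delta)-\operatorname{def}(z',x)\ge\gamma(x;\delta)-CK\sqrt{W\log K}\ge\frac{S_k}{2ab^2}.\tag{5.4}$$
Also $2\gamma(z';\delta)\le\gamma(z';2\delta)\le\gamma(x;2\delta)+\operatorname{def}(z',x)$. Together with (5.4), this gives
$$\operatorname{def}(z',x)\le CS_k/b^2.\tag{5.5}$$

Interlacing implies $\gamma(z';\delta)\le\delta\sum_{i\le m}D_i(z')$. So (5.4) yields
$$\sum_{i\le m}D_i(z')\ge\frac{kW_k}{2ab}.$$
On the other hand, (5.5) and (5.2) at $\delta_k$ give
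$$D_i(z')\le\min\Big(W,\ CW_k+\frac{CkW_k}{ib^2}\Big).$$
The terms $i\le i_0$ of the sum therefore contribute at most $Ci_0W_k+CkW_kb^{-2}(A+\log b)$. For $i_0=\lfloor ck/(ab)\rfloor$ and large $b$, this is at most $kW_k/(4ab)$. Hence $D_{i_0}(z')\ge W_k/(2ab)$, and by (5.1),
$$\Psi(z')\ge cS_k(ab)^{-3/2}.\tag{5.6}$$

Finally let $z''=(z+z')/2$. By Lemma 5.1, $\Psi(z'')\ge\Psi(z')/\sqrt2$ and $2\Psi(z'',x)\ge\Psi(z,x)+\Psi(z',x)$. The inequality $\operatorname{def}(z'',x)\ge0$ then implies
$$\Psi(z)\ge(\sqrt2-1)\Psi(z')-\operatorname{def}(z',x)-\operatorname{def}(z,x).$$
For $b\ge Ca^3$ the bound (5.6) dominates (5.5). Taking $C_1$ large completes the proof. ∎

## 6. From tilings to Brownian patterns

We return to the lattice. The number of lozenges of each type is fixed, so we may center the $\omega$. Give each edge the energy $\xi=\omega_{\rm edge}-\omega_{\text{initial vertex}}$. Up to a common factor, the weight of a tiling is the exponential of the total energy of its paths. The horizontal $\xi$ are i.i.d. with variance $\sigma^2$.

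The weight is a product of functions of single entries of $\lambda$. By the usual monotone coupling, raising the boundary data or imposing lower bounds therefore raises the quenched law. Reflection exchanges two types of lozenges and preserves our assumptions.

The log-partition function of path systems with at most $n$ edges is convex and $C\sqrt n$-Lipschitz in the $\omega$. By Talagrand's inequality [Ta], it deviates from its mean by more than $t\sqrt n$ with probability at most $Ce^{-ct^2}$.

From now on $\varepsilon>0$ is fixed, $N$ is large, and $K,W$ are integers with
$$N^\varepsilon\le K\le N,\qquad W\le N^{3/2},\qquad\ell:=W/K\ge\ell_0,\qquad\Lambda:=\min(K,\ell).\tag{6.1}$$
Here $\ell_0$ is a large constant depending only on the laws of the weights. We will use repeatedly that fixed powers of $\log\ell$ are small compared with fixed powers of $\Lambda$.

**Proposition 6.1.** *W.o.p., whenever (6.1) holds and $D(\lambda^K)\le W$, we have for all $k<K$*
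$$\operatorname{def}(\lambda^k,\lambda^K)\le K^{3/2}W^{1/2}\Lambda^{-1/7}.$$

*Proof.* There are polynomially many positions for an interval of length $W$ containing $\lambda^K$, so assume it is $[0,W]$. Let $\mu,\nu$ be compatible integer rows in it, of lengths $0\le k<k'\le K$. Let $Z(\mu,\nu)$ be the partition function of the lines $k+1,\dots,k'$. We claim that w.o.p., for all such rows,
$$|\log Z(\mu,\nu)-\sigma\Psi(\mu,\nu)|\le CK^2\ell^{1/2}\Lambda^{-1/6}\log\ell.\tag{6.2}$$
There are $e^{O(K\log\ell)}$ rows and as many paths, and $e^{O(K^2\log\ell)}$ patterns. By concentration we may replace $\log Z$ by its mean, with error $CK^{3/2}\sqrt{\ell\log\ell}$. We then make three replacements.

*Gaussian weights.* Dropping the vertical energies and replacing $\log Z$ by the maximal energy costs $CK^2\log\ell$. The maximum is within $CK^2t^{-1}\log\ell$ of $t^{-1}\log\sum e^{t\cdot\text{energy}}$. This function has third derivatives $O(t^2)$ in each of its $O(KW)$ variables. Lindeberg's replacement, as in [Ch], with $t=\ell^{-1/3}$ makes the weights Gaussian at a total cost $CK^2\ell^{1/3}\log\ell$.

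*Removal of the shifts.* The energy is now $\sigma H$, except that path $a$ is shifted by $-a$. Let $q=\lceil\Lambda^{1/2}\rceil$. Changing the shift to $-q\lfloor a/q\rfloor$ keeps the paths edge-disjoint, and costs $CK^2\sqrt{q\log\ell}$ by (3.2).

Fix the paths whose index is divisible by $q$. The groups of paths between them are optimized separately, and each group has a common shift. So the expected maximum is the same with or without the shifts. The fixed paths can be chosen in $\exp O(K^2q^{-1}\log\ell)$ ways. By concentration, exchanging the expectation with the maximum over these choices costs $CK^2\sqrt{\ell q^{-1}\log\ell}$.

*Real patterns.* Passing from integer to real patterns costs $CK^2\sqrt{\log\ell}$, by (3.2).

This proves (6.2). Given $\lambda^K=\nu$, the quenched probability of $\lambda^k=\mu$ is $Z(\emptyset,\mu)Z(\mu,\nu)/Z(\emptyset,\nu)$. Insert (6.2) and sum over the rows $\mu$ whose deficit is too large. ∎

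## 7. The outermost paths

Propositions 5.2 and 6.1 locate path $m$ only when $m/K$ is not too small. The remaining paths cannot be ignored, because they make up whole rows at later scales. We show that they follow the others. The Brownian approximation is too coarse for this, and we use the exact free energy of one lattice path.

**Proposition 7.1.** *For every large enough integer $v_0\le N^2$ there is $v\in[v_0,Cv_0]$ such that the following holds w.o.p., for $N^\varepsilon\le K\le N$, $1\le m\le K$ and polynomially bounded integers $y$. If $\lambda^K_1\le y+vK$ and $\lambda^j_m\le y+vj$ for $m\le j\le K$, then*
$$\lambda^j_1\le y+vj+CvK(m/K)^{1/7}\log v\qquad(1\le j\le K).$$
*The reflected statement also holds.*

*Proof.* **Step 1. Choice of the slope.** Let $f_n(x)$ be the mean log-partition function of one path from $(0,0)$ to $(x,n)$, interpolated linearly in $x\ge0$. Exchanging the tails of two crossing paths shows that $f_n$ is concave. It is also nonnegative, and superadditive in $(n,x)$.

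Let $g(V)=\lim f_n(nV)/n=\sup f_n(nV)/n$. By Martin's theorem [Ma], $g(V)\sim2\sigma\sqrt V$ as $V\to\infty$. (His theorem concerns the maximal energy; entropy and vertical edges add only $O(\log V)$.)

Cutting a path at line $n$, and using concentration and concavity, gives
$$f_{2n}(2x)\le2f_n(x)+C\sqrt{(x+n)\log(x+2)}.$$
On iterating, for $V\ge2$,
$$f_n(nV)/n\ge g(V)-C\sqrt{V\log(nV)/n}.\tag{7.1}$$

Let $v_1$ be a large constant multiple of $v_0$, and let $v$ maximize $g(V)/(V+v_1)^{3/4}$. The asymptotics of $g$ imply $v\asymp v_1$, so $v\in[v_0,Cv_0]$. Thus $g$ lies below a multiple of $(V+v_1)^{3/4}$ and touches it at $v$. Let $\theta\asymp v^{-1/2}$ be the slope of the latter function at $v$. Then
$$f_n(x)\le ng(v)+\theta(x-vn),\qquad g(v)\ge\theta v.\tag{7.2}$$
By strict concavity, if $n\le K$ and $x-vn\ge d$ with $0\le d\le vK$, the first bound improves by $cd^2v^{-3/2}K^{-1}$.

**Step 2. Halving the number of paths.** Put
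$$\epsilon_m=(m/K)^{1/3}\log(vK/m)+K^{-1/2}\log N,\qquad d=C'vK\sqrt{\epsilon_m}.$$
Suppose that $\lambda_1^K\le y+vK$ and $\lambda^j_{m+1}\le y+vj$ for all $j$. Let $y'=\lceil y+v\rceil$. We show that w.o.p.
$$\lambda^j_{\lceil m/2\rceil}\le y'+vj+d\quad\text{for all }j.\tag{7.3}$$
We may assume $d\le vK$, since otherwise (7.3) is automatic.

Condition on the paths $a>m$. Let $n=\lceil(K/m)^{2/3}\rceil$ and
$$p_a(j)=y'+\big\lfloor v\big(j+3n(m+1-a)\big)\big\rfloor .$$
By monotonicity, the first $m$ paths are dominated by $m$ non-intersecting paths with $\lambda^j_a\ge y'+vj$ and $\lambda^K_a=p_a(K)$. These may be started at $(y'-a,a)$. Let $Z_*$ be their partition function.

For a lower bound on $Z_*$, force path $a$ through the points $(p_a(j)-a,j)$ for $j=m,m+n,m+2n,\dots$. Before the first such point let it go right and then up. After the last let it go up and then right. The offsets $3nv$ make all such systems admissible. By (7.1), and concentration for each path,
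$$\log Z_*\ge mKg(v)-CmK\sqrt v\,\epsilon_m .$$

For an upper bound, drop the non-intersection condition. By (7.2) and concentration, each path contributes at most $Kg(v)+CK\sqrt v\,\epsilon_m$ to the logarithm. If (7.3) fails at $j$, then at least $m/2$ paths are beyond $y'+vj+d$ on line $j$. Cut each of them there. By the improved form of (7.2), each loses
$$cd^2v^{-3/2}K^{-1}=cC'^2K\sqrt v\,\epsilon_m .$$
For large $C'$, the quenched probability that (7.3) fails is thus at most $Ke^{-\sqrt K}$.

**Step 3.** Apply Step 2 repeatedly, shifting $y$ each time, until path 1 is reached. The number of uncontrolled paths is at least halved in each step. The shifts add up to at most $CvK(m/K)^{1/7}\log v$. ∎

## 8. The induction over scales

We first collect what has been proved about a single step.

**Proposition 8.1.** *W.o.p. the following hold whenever (6.1) holds and $D(\lambda^K)\le W$. Put $A=(\log\ell)^{15}$.*

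*(a) For $K\Lambda^{-1/100}\le k\le K$, all entries of $\lambda^k$ are within $CW(k/K)^{1/3}$ of the mean of $\lambda^K$.*

*(b) If $\Psi(\lambda^K)\ge K^{3/2}W^{1/2}/A$, then for the same $k$,*
$$D(\lambda^k)\ge(\log\ell)^{-C}W(k/K)^{1/3}.$$

*(c) If $\Psi(\lambda^K)<K^{3/2}W^{1/2}/A$, then $D(\lambda^{\lceil K/M_0\rceil})\le M_0^{-2/3}W$, for a constant $M_0>1$.*

*Proof.* (a) Let $M=K/k$ and $m=\lceil K\Lambda^{-1/10}\rceil$, and let $\bar x$ be the mean of $\lambda^K$. Apply (5.2) to each row $\lambda^j$, $m\le j<K$, always with $\delta=\delta_k=\ell^{-1/2}M^{-1/3}$. By Proposition 6.1, the deficit term is at most $WM^{1/3}\Lambda^{-3/70}\le W_k$. So
$$\lambda^j_m\le\bar x+CW_k+C\ell M^{2/3}j\qquad(m\le j\le K).$$
Proposition 7.1, with $v\asymp\ell M^{2/3}$, now gives
$$\lambda^k_1\le\bar x+CW_k+CWM^{2/3}\Lambda^{-1/70}\log\ell\le\bar x+CW_k .$$
The bound on $\lambda^k_k$ follows by reflection.

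(b) Since $S_k=K^{3/2}W^{1/2}M^{-5/3}$ and $M^{5/3}\le\Lambda^{1/60}$, Proposition 6.1 supplies the hypothesis of Proposition 5.3. Combine its conclusion with $\Psi(\lambda^k)\le Ck^{3/2}D(\lambda^k)^{1/2}$.

(c) Let $m=\lceil KA^{-1/2}\rceil$. By (5.1), $D_m(\lambda^K)\le CW/A$. Apply Proposition 7.1 with $y=\lambda^K_m$ and $v\asymp\ell$, and likewise its reflection. This gives
$$D(\lambda^k)\le CW\big(k/K+(\log\ell)^{-1/14}\big).$$
Choose $M_0$ large, and then $\ell_0$ large. ∎

*Proof of Theorem 2.1.* We use Proposition 8.1 with a smaller value of $\varepsilon$ in (6.1).

(a) Start from $K=N$ and $W=\lceil\max(L,\ell_0)N\rceil$. Using Proposition 8.1(a), pass repeatedly to
$$K'=\lceil K\Lambda^{-1/100}\rceil,\qquad W'=\lceil CW(K'/K)^{1/3}\rceil\le W.$$
At every step
$$K'\le K\Lambda^{-1/200},\qquad\ell'\ge\ell\Lambda^{1/400}.\tag{8.1}$$
While $\ell\le K$, the spacing $\ell$ therefore grows doubly exponentially. Once $\ell>K$, only $O_\varepsilon(1)$ steps remain before $K<N^{\varepsilon/2}$.

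At levels above $k$ we have $\ell\le CN/k$. So a level $k\ge N^{\varepsilon/2}$ is reached in $O(\log\log(CN/k))$ steps. Each step loses a constant factor, and the total loss is $O((N/k)^{\varepsilon/2})$. Smaller $k$ are covered by monotonicity of $D(\lambda^k)$.

(b) Call a level $K$ *good* if, with $W=D(\lambda^K)$, we have $\ell\ge\ell_0$ and the hypothesis of Proposition 8.1(b) holds. By (2.1) and (5.1), the level $N$ is good when $L_0$ is large.

We claim that a good level $K$ is followed by another in $[K\Lambda^{-1/100},K\Lambda^{-1/200}]$. By Proposition 8.1(b), all levels in this range have spacing $D(\lambda^k)/k\ge\ell\Lambda^{1/400}$. The lowest of them has diameter at least
$$(\log\ell)^{-C}W\Lambda^{-1/300}.$$
Suppose none is good. By Proposition 8.1(a), the highest has diameter at most $CW\Lambda^{-1/600}$. Repeated use of Proposition 8.1(c) then bounds the diameter of the lowest by $CW\Lambda^{-1/600-1/300}$. This is a contradiction.

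We thus obtain a sequence of good levels satisfying (8.1). Between consecutive ones, Proposition 8.1(b) loses a factor $(\log\ell)^C$. The total loss down to level $k$ is $\exp O\big((\log\log(CN/k))^2\big)$, which is $O((N/k)^\varepsilon)$. ∎

## 9. The first two rows

It remains to pass from a small power of $N$ down to the levels 1 and 2.

*Proof of Theorem 2.2.* Assume $\varepsilon<1/10$, and put
$$k=\lceil N^{\varepsilon/100}\rceil,\quad k'=k^5,\quad r=N^{2/3-\varepsilon},\quad R=N^{2/3}/k,\quad w=N^{2/3}k^2 .$$
We ignore events of probability smaller than every power of $N$.

**Step 1. Position of the rows.** We have
$$D(\lambda^{k'})\le w,\qquad\lambda^k_1\ge X+2R,\qquad\lambda^k_k\le X-2R.\tag{9.1}$$
The first bound follows from Theorem 2.1(a). For the others, the preceding proof gives a good level $K\in[\sqrt k,k]$, with diameter $W\ge N^{2/3}$. By (3.2), applied to the paths and then to the holes, the mean of a good row is at least $W/A^3$ away from both of its ends. By Proposition 8.1(a), $X$ is within $CW\Lambda^{-1/300}$ of this mean. This gives (9.1).

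By [KMT], the partial sums of the horizontal energies on the lines $j\le k'$ can be coupled with $\sigma B_j$ to within $\log^2N$. Up to a common constant, the quenched log-probability of the first $k'$ rows is then
$$\sigma H(\lambda^1,\dots,\lambda^{k'})+\log Z(\lambda^{k'},\lambda^N)+O(k'^3).\tag{9.2}$$
There are $N^{O(k'^2)}$ choices for these rows. So the sampled rows maximize the first two terms of (9.2) to within $k'^4$.

**Step 2. A fixed location.** Fix $s$. Let $M_i(u)$ be the maximal Brownian energy of a path from $(s+u,i)$ to $(s+R,k)$. For $j=1,2$, define the event
$$\mathcal R_j(s)=\{M_{j+1}(0)\ge M_1(0)-k\sqrt r\}.$$
We claim that $s-3r\le X\le\lambda^j_1\le s$ implies $\mathcal R_j(s)$.

Indeed, the jump locations $(\lambda^i_1)_{i<k}$ of the first path may be increased up to $\lambda^k_1$ without violating interlacing. Let $\gamma$ be obtained by raising them to at least $s$. This changes the energy by $O(\sqrt{kr})$. Let $\Gamma$ be optimal for $M_1(0)$. By (3.1), the energy gained in passing from $\gamma$ to $\gamma\vee\Gamma$ equals that lost in passing from $\Gamma$ to $\gamma\wedge\Gamma$. The latter is at least $M_1(0)-M_{j+1}(0)$. Near-maximality in (9.2) proves the claim.

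The process $M_{j+1}(u)$ has the law of the top eigenvalue of a Hermitian Brownian motion at time $R-u$. Testing against the top eigenvector at time $R$ gives
$$M_{j+1}(u)\ge(1-u/R)M_{j+1}(0)+b(u),$$
where $b$ is a Brownian bridge of duration $R$, independent of $B_1,\dots,B_j$. Also $M_{j+1}(0)\le3\sqrt{kR}$. So $\mathcal R_j(s)$ implies
$$B_i(s+u)-B_i(s)+b(u)-3u\sqrt{k/R}\le k\sqrt r\qquad(u\le R/k,\ i\le j).$$

On this time interval, $b(u)-3u\sqrt{k/R}$ has a density with respect to Brownian motion whose moments are all bounded. With a Brownian motion in its place, the probability is $O((k^3r/R)^{1/2})$ for $j=1$. For $j=2$ it is $O((k^3r/R)^{3/4})$, the survival probability of planar Brownian motion in a wedge of angle $2\pi/3$ [Sp]. By Hölder's inequality,
$$\mathbb P(\mathcal R_1(s))\to0,\qquad\mathbb P(\mathcal R_2(s))\le C(k^4N^{-\varepsilon})^{2/3}.$$
The first estimate, with $s=y+r$, proves the assertion about $X$.

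**Step 3. The random location.** If $D(\lambda^2)\le r$, then for some $s\in r\mathbb Z$ within $3r$ of $X$, both $\mathcal R_2(s)$ and its mirror image at $s-3r$ occur. These two events are independent.

Partition the line into intervals $J$ of length $w$, and write $3J,5J,7J$ for their concentric dilates. Let $\mathcal B_J$ be the event that such a pair occurs with $s$ within $3r$ of $J$. It depends only on the increments of $B_1,\dots,B_k$ in $3J$, and
$$\mathbb P(\mathcal B_J)\le C\frac wr(k^4N^{-\varepsilon})^{4/3}\le Ck^8N^{-\varepsilon/3}\to0 .$$

We must show that $X$ does not favour the intervals where $\mathcal B_J$ occurs. Resample the increments of $B_1,\dots,B_k$ in $3J$. This changes the energy of every pattern by $O(k^{3/2}\sqrt w)$. Then add to each of $B_1,\dots,B_{k'}$ the trapezoidal function $\phi$ that equals $k^2\sqrt w/k'$ on $3J$ and vanishes outside $5J$. This adds $\sum_a\phi(\lambda_a^{k'})$ to $H$, up to a constant.

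The squared Cameron–Martin norm of this shift is $2/k$. So the new law has density at most 2 with respect to the old one, outside a negligible event. Generate the weights on the first $k'$ lines from the new Brownian motions by the same coupling, keep the other weights, and sample a new tiling. Its turning point $X'$ is independent of $\mathcal B_J$.

If $X\in J$, the old row $k'$ lies in $3J$. The old pattern then gains $k^2\sqrt w$ on every pattern whose row $k'$ avoids $5J$. This exceeds all other changes and errors in (9.2). So the new row $k'$ meets $5J$, and $X'\in7J$ by (9.1). Up to negligible terms,
$$\mathbb P(X\in J,\ \mathcal B_J)\le\mathbb P(\mathcal B_J)\,\mathbb P(X'\in7J)\le2\,\mathbb P(\mathcal B_J)\,\mathbb P(X\in7J).$$
Summing over $J$ gives $\mathbb P(D(\lambda^2)\le r)\to0$.

The last assertion of the theorem follows from this, Theorem 2.1, and the monotonicity of $D(\lambda^k)$. ∎
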